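\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\mS}{\textup{\texttt{(S)}}}
\newcommand{\mI}{\textup{\texttt{(I)}}}
\newcommand{\mA}{\textup{\texttt{(A)}}}

\title[Isomorphism of generalized Baumslag--Solitar groups]{The isomorphism problem for generalized Baumslag--Solitar groups is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
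We study the isomorphism problem for generalized Baumslag--Solitar groups, the fundamental groups of finite graphs of infinite cyclic groups. Isomorphism of such groups is generated by a short list of moves on labelled graphs, and algorithms are known for several special classes.

We prove that there is no algorithm in general, even for graphs with one vertex and a fixed number of edges, and even when one of the two groups is fixed. The main step is to describe move equivalence, for a suitable family of graphs, by legal row additions in integer matrices of determinant one.

As an application, isomorphism of arbitrary finitely presented groups reduces computably to isomorphism of generalized Baumslag--Solitar groups.
\end{abstract}

\maketitle

\section{Introduction}

A generalized Baumslag--Solitar group, or GBS group, is the fundamental group of a finite graph of groups whose vertex and edge groups are all infinite cyclic. Graphs with one vertex give the groups
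\begin{equation}\label{eq:rose}
\langle a,t_1,\dots,t_d\mid t_ia^{p_i}t_i^{-1}=a^{q_i},\ 1\le i\le d\rangle .
\end{equation}
For $d=1$ these were classified by Moldavanskii \cite{Mol}. Forester \cite{F02} made the general classification problem geometric: apart from three exceptional groups, two graphs define isomorphic groups exactly when they are joined by certain elementary moves. Clay and Forester \cite{CF09} then found moves which stay among reduced graphs. This does not give an algorithm, because one group may have infinitely many reduced graphs.

The problem has therefore been attacked class by class. It is decidable when the modular homomorphism takes no integer value other than $\pm1$ (Forester \cite{F06}), when the outer automorphism group has no nonabelian free subgroup (Levitt \cite{Lev}), when the graph has first Betti number at most one (Clay and Forester \cite{CF08}), and when there is only one mobile edge (Dudkin \cite{Dud}). The work closest to ours is that of Ascari, Casals-Ruiz and Kazachkov \cite{ACK1,ACK2,ACK3}. They reduce the problem to graphs with one vertex, and solve it for a broad class of flexible configurations and for $d=2$. To our knowledge, the general problem has remained open.

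We settle it in the negative. For every computably enumerable equivalence relation $\approx$ on $\N_0$, we construct one presentation \eqref{eq:rose} such that the groups $G_k$, obtained by multiplying the last exponent $q_d$ by $2^k3^{k^2}5^{k^3}$, satisfy
\[
G_k\cong G_l\iff k\approx l .
\]
This is Theorem~\ref{thm:main}. It follows that there is a single GBS group which no algorithm can recognize among the presentations \eqref{eq:rose}.

The idea of comparing moves with matrix operations is taken from the geometric classification of graph $C^*$-algebras by Eilers, Restorff, Ruiz and S\o rensen \cite{ERRS}. They put graphs in a standard form governed by a partially ordered set of components, translate moves into \emph{legal} row and column additions, and so characterize move equivalence by matrices, with determinants as obstructions. In their setting, Boyle's factorization theorem \cite{Boy} breaks every block equivalence of determinant one into legal additions. We set up the same kind of dictionary for labelled graphs, but design the partially ordered set so that legality is a serious restriction. The nonlinearity of determinant conditions, noted as a computational obstacle in \cite[Section~7.1]{ERRS}, can then be used to encode Hilbert's tenth problem. We need none of the theorems of \cite{ERRS}.

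There are three ingredients. The first is a \emph{ladder}: a matrix with a cursor, in which only the row at the cursor can be changed, and the cursor can leave a row only when that row lies in a prescribed coset. The second is a commutative monoid whose divisibility relation forces the edges of a graph to obey these rules. Here we use two known ideas. The connection between GBS groups and presentations of commutative monoids appears in Wei\ss's work on the conjugacy problem \cite{Wei}, and the treatment of edges as vectors, with some ends confined to minimal regions, is from \cite{ACK1,ACK2}. The third ingredient is a ladder in which the cursor can travel from the first rows to the last only if the first rows store a solution of a given Diophantine system.

Section~\ref{sec:general} recalls the moves and states the results that we quote. Section~\ref{sec:specific} introduces ladders, their monoids and the graphs in standard form. In Section~\ref{sec:moves} we characterize move equivalence of these graphs by matrices. The main theorem is proved in Section~\ref{sec:groups}, and its consequences are drawn in Section~\ref{sec:applications}.

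\section{General preliminaries}\label{sec:general}

\subsection{Labelled graphs and their groups}

Graphs are finite, connected and unoriented, and may have loops and multiple edges. Every edge, including a loop, has two \emph{ends}, each attached at a vertex.

\begin{definition}
A \emph{labelled graph} $\Gamma$ is a graph with a nonzero integer assigned to each end. It is \emph{reduced} if every edge having a label $\pm1$ is a loop. A \emph{rose} is a labelled graph with one vertex.

Place a copy of $\Z$ at every vertex and edge, and for each end include the edge group in the vertex group by multiplication by the label. The fundamental group of this graph of groups is denoted $G(\Gamma)$.
\end{definition}

We identify isomorphic labelled graphs. Every rose is reduced, and the rose with loops labelled $(p_1,q_1),\dots,(p_d,q_d)$ has the group \eqref{eq:rose}. Replacing the generator of a vertex or edge group by its inverse alters only the signs of some labels. We call this a \emph{sign change}.

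\subsection{Moves on labelled graphs}

\begin{definition}[Move \mS: Slide]
Let $e$ and $f$ be distinct edges. Suppose that $f$ has an end labelled $p$ at $v$ and its other end labelled $q$ at $v'$, where $v=v'$ is allowed. If an end of $e$ at $v$ has label $cp$ with $c\in\Z$, move that end to $v'$ and label it $cq$. We say that $e$ \emph{slides over} $f$.
\end{definition}

\begin{definition}[Move \mI: Induction]
Suppose that $v$ supports a loop labelled $(1,b)$, and let $c$ divide $b$. Multiply the labels of all other ends at $v$ by $c$.
\end{definition}

\begin{definition}[Move \mA]
Suppose that $v$ supports a loop labelled $(p,pb)$, and let $c$ divide $b$. Delete this loop. Add a new vertex $v'$, a loop at $v'$ labelled $(1,b)$, and an edge labelled $p$ at $v$ and $c$ at $v'$.
\end{definition}

The inverse of a slide is a slide. All the moves preserve the isomorphism class of the group. We need this only for slides in a rose, where it amounts to replacing a stable letter $t_e$ by $t_ft_e$, once the loops are suitably oriented.

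For the converse we quote the following result. Forester's theorem places all the graphs for one group in a single deformation space, and \cite[Theorem~1.1]{CF09} connects the reduced members of a deformation space. See \cite[Section~2]{CF08} for the formulation with labelled graphs.

\begin{theorem}[\cite{F02,CF09}]\label{thm:CF}
Let $\Gamma$ and $\Gamma'$ be reduced labelled graphs with $G(\Gamma)\cong G(\Gamma')$, and assume that this group is not $\Z$, $\Z^2$ or the Klein bottle group. Then there is a finite sequence of reduced labelled graphs from $\Gamma$ to $\Gamma'$ in which each step is a sign change, one of the moves \mS, \mI, \mA, or the inverse of such a move.
\end{theorem}

\subsection{Monoids and Diophantine sets}

We quote two more results. Affine functions and equations always have integer coefficients.

\begin{theorem}[R\'edei \cite{Red}]\label{thm:redei}
Every congruence on a finitely generated free commutative monoid is generated by finitely many pairs.
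\end{theorem}

\begin{theorem}[Davis, Putnam, Robinson, Matiyasevich; see \cite{Mat}]\label{thm:DPRM}
Let $D\subseteq\Z^2$ be computably enumerable. There is a finite system of equations in unknowns $x_1,\dots,x_m$, each either affine or of the form $x_i=x_jx_k$, whose set of solutions $\Sigma\subseteq\Z^m$ satisfies
\[
D=\{(x_1,x_2)\mid x\in\Sigma\}.
\]
\end{theorem}

This version follows from the usual one by writing each unknown in $\N_0$ as a sum of four squares and giving every intermediate product its own unknown.

\section{Specific preliminaries}\label{sec:specific}

\subsection{Ladders and legal row operations}

\begin{definition}
Let $n\ge1$ and $\Lambda=\Z^{n+1}$. A \emph{ladder} consists of subgroups $A_1,\dots,A_n$ of $\Lambda$ together with two cosets $P_i$ and $Q_i$ of $A_i$ for each $i$.

A \emph{position} is a pair $\pi=(W,\tau)$, consisting of a matrix $W\in\SL(n+1,\Z)$ with rows $w_0,\dots,w_n$ and a \emph{cursor} $\tau\in\{0,\frac12,1,\dots,n-\frac12,n\}$, such that
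\begin{equation}\label{eq:position}
w_j\in P_{j+1}\quad\text{for }j<\tau,\qquad w_j\in Q_j\quad\text{for }j>\tau .
\end{equation}
Positions $(W,\tau)$ and $(W',\tau')$ are \emph{adjacent at} $j\in\{0,\dots,n\}$ if $W$ and $W'$ agree outside row $j$ and both $\tau$ and $\tau'$ lie in $[j-\frac12,j+\frac12]$. We write $\sim$ for the equivalence relation generated by adjacency.
\end{definition}

One may think of a gate at $i-\frac12$, which is open when $w_{i-1}\in P_i$ and $w_i\in Q_i$. Note that along a sequence of adjacent positions the cursor cannot jump over any of the values $i-\frac12$.

We fix a ladder until the end of Section~\ref{sec:moves}.

\subsection{The monoid of a ladder}

Let $\Omega=\Lambda\oplus\Z^{n+1}$, and let $\varepsilon_0,\dots,\varepsilon_n$ be the standard basis of the second summand. For $1\le i\le n$ put
\[
K_i=A_i+\Z(\varepsilon_{i-1}+u)+\Z(\varepsilon_i+u'),\qquad u\in P_i,\ u'\in Q_i .
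\]
This subgroup of $\Omega$ does not depend on the choice of $u$ and $u'$, and
\begin{equation}\label{eq:K}
K_i\cap(\varepsilon_j+\Lambda)=
\begin{cases}
\varepsilon_j+P_i&\text{if }j=i-1,\\
\varepsilon_j+Q_i&\text{if }j=i,\\
\emptyset&\text{otherwise.}
\end{cases}
\end{equation}

Let $S_i$ be a copy of $K_i$, let $S_\infty$ be a copy of $\Omega$, and form the disjoint union
\[
S=\{1\}\sqcup\{\sigma_0,\dots,\sigma_n\}\sqcup S_1\sqcup\dots\sqcup S_n\sqcup S_\infty .
\]
Define $h\colon S\to\Omega$ by $h(1)=0$, by $h(\sigma_j)=\varepsilon_j$, and by the given identifications on $S_1,\dots,S_n,S_\infty$. We say that $s$ \emph{lies over} $h(s)$.

\begin{definition}\label{def:product}
We multiply in $S$ as follows. The element $1$ is the identity. For $s,s'\ne1$, the product $ss'$ lies over $h(s)+h(s')$. It belongs to $S_i$ if $s$ and $s'$ belong to the same $S_i$, and to $S_\infty$ in all other cases.
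\end{definition}

A product of three elements different from $1$, however bracketed, lies over the sum of their images. It belongs to $S_i$ if all three do, and to $S_\infty$ otherwise. So $S$ is a commutative monoid, and it is finitely generated because the groups $K_i$ and $\Omega$ are. Under divisibility the pieces $\{\sigma_0\},\dots,\{\sigma_n\},S_1,\dots,S_n$ are pairwise incomparable and lie between $\{1\}$ and $S_\infty$. This partial order takes the place of the component poset of \cite{ERRS}.

The \emph{tuple} $(\xi_0,\dots,\xi_n)$ of a position $(W,\tau)$ is defined by
\[
h(\xi_j)=\varepsilon_j+w_j,\qquad
\xi_j\in
\begin{cases}
S_{j+1}&\text{if }j<\tau,\\
S_\infty&\text{if }j=\tau,\\
S_j&\text{if }j>\tau.
\end{cases}
\]
These elements exist by \eqref{eq:position} and \eqref{eq:K}, and they determine the position.

\begin{lemma}\label{lem:tuples}
Let $\xi_0,\dots,\xi_n\in S_1\cup\dots\cup S_n\cup S_\infty$ satisfy $h(\xi_j)=\varepsilon_j+w_j$, where the $w_j$ are the rows of a matrix in $\SL(n+1,\Z)$. They form the tuple of a position if and only if each of $S_1,\dots,S_n$ contains at least one of them.
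\end{lemma}

\begin{proof}
For a position, $S_i$ contains $\xi_{i-1}$ if $\tau>i-1$, and contains $\xi_i$ otherwise.

Conversely, suppose that each of $S_1,\dots,S_n$ is occupied. By \eqref{eq:K}, only $\xi_{i-1}$ and $\xi_i$ can lie in $S_i$. As there are $n+1$ entries, either exactly one entry $\xi_j$ lies in $S_\infty$, or exactly one $S_j$ contains two entries, and these cases exclude each other. Put $\tau=j$ in the first case and $\tau=j-\frac12$ in the second. Working outwards from $\tau$, we find that $\xi_i\in S_{i+1}$ for $i<\tau$ and $\xi_i\in S_i$ for $i>\tau$. Now \eqref{eq:K} gives \eqref{eq:position}.
\end{proof}

The next lemma is the reason for the definition of $S$.

\begin{lemma}\label{lem:division}
Let $(\xi_0,\dots,\xi_n)$ be the tuple of a position $(W,\tau)$, and let $0\le j\le n$.
\begin{enumerate}[(i)]
\item\label{div:a} The element $\sigma_j$ is not a multiple of any $\xi_i$, nor of any $\sigma_i$ with $i\neq j$.
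\item\label{div:b} If $\xi_j$ is a multiple of some $\sigma_i$, where $i=j$ is allowed, then $\tau=j$.
\item\label{div:c} Let $i\ne j$ and $\{\alpha,\alpha'\}=\{\sigma_i,\xi_i\}$. If $\xi_j=s\alpha$ with $s\in S$, then replacing $\xi_j$ by $s\alpha'$ gives the tuple of a position adjacent to $(W,\tau)$ at $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
No product of two elements different from $1$ equals $\sigma_j$, which gives \ref{div:a}. Every multiple of $\sigma_i$ other than $\sigma_i$ itself lies in $S_\infty$, which gives \ref{div:b}.

In \ref{div:c} we have $s\ne1$, because $h(\xi_j)\in\varepsilon_j+\Lambda$ and $h(\alpha)\in\varepsilon_i+\Lambda$. Hence $s\alpha'$ belongs to $S_1\cup\dots\cup S_n\cup S_\infty$. It lies over $\varepsilon_j+w_j\pm w_i$, so the new matrix has determinant one. If $\xi_j\in S_\infty$, then $\tau=j$. If $\xi_j\in S_k$ with $k\le n$, then $\alpha\in S_k$ by Definition~\ref{def:product}. In that case $\alpha=\xi_i$ shares $S_k$ with $\xi_j$, so $\tau=j\pm\frac12$. In both cases $|\tau-j|\le\frac12$, and $S_1,\dots,S_n$ are all occupied by entries other than $\xi_j$. By Lemma~\ref{lem:tuples} the new tuple comes from a position $(W',\tau')$. The same argument, applied to the reverse replacement, gives $|\tau'-j|\le\frac12$.
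\end{proof}

\subsection{Standard form}\label{sec:standard}

For a finite set $\Pi$ of primes, let $\langle\Pi\rangle$ be the multiplicative monoid of positive integers which it generates. This is a free commutative monoid. We choose
\begin{itemize}
\item a finite set $\Pi$ of primes and a surjective homomorphism $\theta\colon\langle\Pi\rangle\to S$;
\item a finite set $\mathcal B$ of pairs generating the congruence $\{(p,q)\mid\theta(p)=\theta(q)\}$ on $\langle\Pi\rangle$, which exists by Theorem~\ref{thm:redei};
\item a prime $\ell\notin\Pi$.
\end{itemize}
We extend $\theta$ multiplicatively to all nonzero integers by sending $-1$ and every prime outside $\Pi$ to $1$.

\begin{definition}
Let $\pi$ be a position with tuple $(\xi_0,\dots,\xi_n)$. A rose is in \emph{standard form for} $\pi$ if it consists of
\begin{itemize}
\item one \emph{base loop} labelled $(p,q)$ for each $(p,q)\in\mathcal B$, and
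\item one \emph{row loop} for each $j=0,\dots,n$, whose two labels lie in $\ell\langle\Pi\rangle$ and have images $\sigma_j$ and $\xi_j$ under $\theta$.
\end{itemize}
\end{definition}

Such a rose exists for every position. The base loops let us calculate in $S$, and the factor $\ell$ prevents them from sliding over the row loops.

\section{Classifying move equivalence}\label{sec:moves}

\subsection{Row operations as slides}

\begin{lemma}\label{lem:slides}
Consider a rose consisting of the base loops and some further loops with labels in $\ell\langle\Pi\rangle$. Let $u$ be a label of one of the further loops. Each of the following changes can be made by slides, leaving all other labels as they are.
\begin{enumerate}[(i)]
\item\label{sl:a} Replace $u$ by any $u'\in\ell\langle\Pi\rangle$ with $\theta(u')=\theta(u)$.
\item\label{sl:b} If another of the further loops has labels $p$ and $q$, in either order, and $\theta(u)=s\theta(p)$, replace $u$ by any $u'\in\ell\langle\Pi\rangle$ with $\theta(u')=s\theta(q)$.
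\end{enumerate}
\end{lemma}

\begin{proof}
In \ref{sl:a}, the choice of $\mathcal B$ lets us pass from $u/\ell$ to $u'/\ell$ by finitely many replacements $cp\leftrightarrow cq$ with $(p,q)\in\mathcal B$ and $c\in\langle\Pi\rangle$. After multiplication by $\ell$, these are slides over base loops. For \ref{sl:b}, choose $c\in\langle\Pi\rangle$ with $\theta(c)=s$. Change $u$ to $cp$ by \ref{sl:a}, slide to obtain $cq$, and apply \ref{sl:a} again.
\end{proof}

\begin{proposition}\label{prop:realize}
Let $R$ and $R'$ be in standard form for $\pi$ and $\pi'$. If $\pi\sim\pi'$, then $R$ and $R'$ are joined by slides.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:slides} we may work with tuples in place of labels. We may also assume that $\pi=(W,\tau)$ and $\pi'=(W',\tau')$ are adjacent at $j$.

First we bring $\xi_j$ into $S_\infty$. If $\tau\neq j$, then $\xi_j$ shares a group $S_k$ with some other entry $\xi_i$. Write $\xi_j=s\xi_i$ with $s\in S_k$, and replace $\xi_j$ by $s\sigma_i\in S_\infty$. This subtracts $w_i$ from row $j$.

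An element of $S_\infty$ can be written as $s\sigma_i$, and also as $s'\xi_i$, with $s,s'\in S_\infty$, for any $i\ne j$. So we can now add or subtract any other row to or from row $j$, while keeping the $j$th entry of the tuple in $S_\infty$. The rows of $W$ form a basis of $\Lambda$, so $w_j'=\sum_ic_iw_i$ with $c_i\in\Z$, and $c_j=\det W'=1$. Hence we can reach the position $(W',j)$ from $\pi$. By the same argument we can reach it from $\pi'$.
\end{proof}

\subsection{Move equivalence versus legal row operations}

The moves do not preserve standard form, and may create new vertices. We therefore describe a larger class of graphs which they do preserve.

\begin{definition}\label{def:carry}
Let $\pi$ be a position with tuple $(\xi_0,\dots,\xi_n)$, and let $\Gamma$ be a labelled graph. Suppose that some vertices $v$ are designated as \emph{base vertices} and are given elements $\mu(v)\in S$. The \emph{value} of an end labelled $p$ at a base vertex $v$ is $\theta(p)\mu(v)$.

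We say that $\Gamma$ \emph{carries} $\pi$ if such data can be chosen, and the edges can be partitioned into \emph{base edges} and \emph{handles} $H_0,\dots,H_n$, so that the following hold.
\begin{enumerate}[(i)]
\item Both ends of a base edge are at base vertices, have labels prime to $\ell$, and have the same value.
\item Every end at a base vertex which belongs to a handle has its label divisible by $\ell$.
\item Each $H_j$ has one of two forms.
\begin{itemize}
\item A \emph{closed} handle is a single edge, with both ends at base vertices, of values $\sigma_j$ and $\xi_j$.
\item An \emph{open} handle consists of a loop at a non-base vertex $v'$ and an edge, the \emph{stem}, from $v'$ to a base vertex. The end of the stem at the base vertex has value $\sigma_j$. The loop is labelled $(\pm1,b)$, where $\theta(b)\sigma_j=\xi_j$. No other edge meets $v'$.
\end{itemize}
\end{enumerate}
\end{definition}

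A rose in standard form for $\pi$ carries $\pi$, with $\mu=1$. Note that by Lemma~\ref{lem:division}\ref{div:b},
\begin{equation}\label{eq:open}
H_j\text{ is open}\quad\Longrightarrow\quad\tau=j .
\end{equation}
Note also that no condition is placed on the label of a stem at its non-base vertex.

\begin{proposition}\label{prop:invariance}
Let $\Gamma$ and $\Gamma'$ be reduced labelled graphs which differ by a sign change, by one of the moves \mS, \mI, \mA, or by the inverse of such a move. If $\Gamma$ carries $\pi$, then $\Gamma'$ carries a position $\pi'\sim\pi$.
\end{proposition}

\begin{proof}
Sign changes have no effect on Definition~\ref{def:carry}. We go through the moves. The position will stay the same in every case except (c).

\smallskip
\emph{Move \mS.} Suppose that an end of $e$ slides over $f$.

(a) Let $f$ be a base edge. The two ends of $f$ have equal values and labels prime to $\ell$. So the slide changes neither the value of the moving end nor whether $\ell$ divides its label.

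(b) Let $e$ be a base edge and let $f$ belong to a handle. The slide starts at a base vertex, where the label of $f$ is divisible by $\ell$ and that of $e$ is not. So this case does not occur.

(c) Let $e\in H_j$ and $f\in H_i$ with $i\ne j$. The slide starts at a base vertex, and the value of the moving end is a multiple of $\sigma_i$ or of $\xi_i$. By Lemma~\ref{lem:division}\ref{div:a} this value is not $\sigma_j$. So $H_j$ is closed and the value is $\xi_j$. If $H_i$ were open, then $\xi_j$ would be a multiple of $\sigma_i$. Lemma~\ref{lem:division}\ref{div:b} would give $\tau=j$, whereas \eqref{eq:open} gives $\tau=i$. Thus $H_i$ is closed, and the slide replaces $\xi_j=\theta(c)\alpha$ by $\theta(c)\alpha'$, where $\{\alpha,\alpha'\}=\{\sigma_i,\xi_i\}$. The new label is divisible by $\ell$. By Lemma~\ref{lem:division}\ref{div:c}, $\Gamma'$ carries a position adjacent to $\pi$.

(d) Let $e$ and $f$ belong to the same handle, which must be open. If the stem slides over the loop, only its label at the non-base vertex changes. The end of the loop labelled $\pm1$ cannot slide over the stem, since the stem would then have a label $\pm1$ and $\Gamma$ would not be reduced. The other end of the loop cannot do so either, since $\Gamma'$ would then have a non-loop edge with a label $\pm1$.

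\smallskip
\emph{Move \mI\ and its inverse.} At a non-base vertex, only the label of the stem at that vertex changes. Suppose that $v$ is a base vertex. The loop labelled $(1,b)$ is then a base edge, so $\ell\nmid b$ and $\theta(b)\mu(v)=\mu(v)$. If the other labels at $v$ are multiplied by $c$, replace $\mu(v)$ by $\theta(b/c)\mu(v)$. If they are divided by $c$, replace $\mu(v)$ by $\theta(c)\mu(v)$. In both cases these ends keep their values, divisibility by $\ell$ is unaffected, and the two ends of the loop still have equal values.

\smallskip
\emph{Move \mA.} Let the loop at $v$ be labelled $(p,pb)$. Since $\Gamma'$ is reduced, $|p|>1$. So neither label of the loop is $\pm1$, and $v$ is a base vertex.

If the loop is a base edge, then $\theta(pb)\mu(v)=\theta(p)\mu(v)$. We make $v'$ a base vertex with $\mu(v')=\theta(pb/c)\mu(v)$. Then
\[
\theta(c)\mu(v')=\theta(p)\mu(v),\qquad \theta(b)\mu(v')=\mu(v'),
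\]
and the new labels divide $pb$. So both new edges qualify as base edges.

Otherwise the loop is a closed handle $H_j$. Since $\sigma_j$ is not a multiple of $\xi_j$, the end labelled $p$ has value $\sigma_j$, and $\xi_j=\theta(b)\sigma_j$. The move turns $H_j$ into an open handle.

\smallskip
\emph{The inverse of Move \mA.} We use the notation of the move, so that $v'$ is the vertex to be removed. If $v'$ is not a base vertex, an open handle $H_j$ is replaced by a loop with labels divisible by $\ell$ and with values $\sigma_j$ and $\theta(b)\sigma_j=\xi_j$. This is a closed handle.

If $v'$ is a base vertex, its loop labelled $(1,b)$ is a base edge, so $b$ and $c$ are prime to $\ell$. The edge from $v'$ to $v$ is then a base edge as well. Hence $v$ is a base vertex, $\ell\nmid pb$, and
\[
\theta(pb)\mu(v)=\theta(c)\theta(b)\mu(v')=\theta(c)\mu(v')=\theta(p)\mu(v).
\]
So the new loop qualifies as a base edge.
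\end{proof}

\begin{theorem}\label{thm:dictionary}
Let $R$ and $R'$ be in standard form for positions $\pi$ and $\pi'$ of the same ladder. The following are equivalent.
\begin{enumerate}[(1)]
\item\label{d:1} $\pi\sim\pi'$.
\item\label{d:2} $R$ and $R'$ are joined by slides.
\item\label{d:3} $G(R)\cong G(R')$.
\end{enumerate}
\end{theorem}

\begin{proof}
Proposition~\ref{prop:realize} gives \ref{d:1}$\Rightarrow$\ref{d:2}, and \ref{d:2}$\Rightarrow$\ref{d:3} holds because slides preserve the group.

Assume \ref{d:3}. The rose $R$ has at least two loops, so $G(R)$ maps onto a nonabelian free group and Theorem~\ref{thm:CF} applies. By Proposition~\ref{prop:invariance}, $R'$ carries some position $\pi''\sim\pi$. The single vertex $v$ of $R'$ must be a base vertex, so all handles are closed. By divisibility by $\ell$, the handles are exactly the row loops of $R'$.

Let $(\xi_j')$ be the tuple of $\pi'$. The values at the ends of the $j$th row loop are $\mu(v)\sigma_j$ and $\mu(v)\xi_j'$. The element $\sigma_0$ occurs among these values, and this forces $\mu(v)=1$. So the $j$th row loop is the handle $H_j$, and $\pi''$ has the same tuple as $\pi'$. Thus $\pi''=\pi'$.
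\end{proof}

\begin{example}
Let $n=2$, and let $e_0,e_1,e_2$ be the standard basis of $\Lambda$. For $c\in\Z$ consider the ladder
\[
P_1=\{e_0\},\quad Q_1=\{e_1\},\quad P_2=ce_1+\Z e_0,\quad Q_2=e_2+\Z e_0 .
\]
Let $\pi_k$ be the position with rows $e_0,e_1,e_2+ke_0$ and cursor $\frac12$. If $c=1$, the cursor can go to the last row and back, so all the $\pi_k$ define the same group. If $c\ne1$, no position has cursor $\frac32$, since its determinant would be $c$. The last row can then never change, and the groups are pairwise nonisomorphic.
\end{example}

\section{Classifying groups}\label{sec:groups}

In the example, passage through a gate depends on one determinant. We now use many gates, and let their determinants depend on parameters stored in the first two rows and the last row.

\subsection{Equations as determinants}

For $(d_1,d_2)\in\Z^2$ put
\[
L(d_1,d_2)=\{z\in\Z^3\mid z_2=d_1z_1-d_2,\ z_3=d_1z_2-d_2z_1\}.
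\]
This is the set of integer points on a line. Fix a computably enumerable set $D\subseteq\Z^2$, and let $\Sigma\subseteq\Z^m$ be as in Theorem~\ref{thm:DPRM}. We call $(x,y,z)\in\Z^m\times\Z^m\times\Z^3$ a \emph{solution} if
\[
x=y\in\Sigma\quad\text{and}\quad z\in L(x_1,x_2).
\]

\begin{lemma}\label{lem:tests}
There are $3\times3$ matrices $M_0,\dots,M_r$, with $r\ge2$, whose first, second and third rows are affine functions of $x$, of $y$ and of $z$ respectively, such that
\begin{enumerate}[(i)]
\item\label{t:a} $M_0=M_r=I$, and $M_j$ differs from $M_{j-1}$ in at most one column;
\item\label{t:b} $\det M_j(x,y,z)=1$ for all $j$ if and only if $(x,y,z)$ is a solution;
\item\label{t:c} the third rows of the matrices $M_j(x,y,z)$ together determine $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The solutions are defined by the affine equations of $\Sigma$, the equations $x_i=1\cdot y_i$, an equation $x_i=x_j\cdot y_k$ for each product equation of $\Sigma$, and
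\begin{equation}\label{eq:z}
z_2=z_1\cdot x_1+(-1)\cdot y_2,\qquad z_3=z_2\cdot x_1+(-z_1)\cdot y_2 .
\end{equation}
Each of these has the form $\beta=\alpha_1\gamma_1+\alpha_2\gamma_2$. Here $\alpha_1,\alpha_2,\beta$ are affine functions of one of the blocks $x,y,z$, and $\gamma_1,\gamma_2$ are affine functions of the other two blocks, one each. Some of these functions may be zero.

If the block of $\alpha_1,\alpha_2,\beta$ is $z$, we associate to the equation the sequence $I,B_1,B_2,B_3,B_2,B_1,I$, where
\[
B_1=\begin{pmatrix}1&0&0\\0&1&0\\\alpha_1&0&1\end{pmatrix},\quad
B_2=\begin{pmatrix}1&0&0\\0&1&0\\\alpha_1&\alpha_2&1\end{pmatrix},\quad
B_3=\begin{pmatrix}1&0&\gamma_1\\0&1&\gamma_2\\\alpha_1&\alpha_2&1+\beta\end{pmatrix}.
\]
Consecutive terms differ in at most one column. We have $\det B_1=\det B_2=1$ and
\[
\det B_3=1+\beta-\alpha_1\gamma_1-\alpha_2\gamma_2 .
\]
If the block is $x$ or $y$, we conjugate this sequence by the appropriate permutation matrix. Concatenating the sequences for all the equations gives \ref{t:a} and \ref{t:b}. The equations \eqref{eq:z} contribute the entries $z_1$, $z_2$ and $1+z_3$ to the third rows, which gives \ref{t:c}.
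\end{proof}

Next we turn these column changes into row changes of a larger matrix. For $1\le j\le r$ choose $c(j)\in\{1,2,3\}$ such that $M_j-M_{j-1}$ vanishes outside column $c(j)$. Let $V$ be the $3\times r$ matrix whose $j$th column is column $c(j)$ of $M_j-M_{j-1}$. For $0\le j\le r$ let $U_j$ be the $r\times3$ matrix whose $i$th row is the $c(i)$th standard basis vector if $i\le j$, and is zero if $i>j$. Then $I_3+VU_j=M_j$, and so
\begin{equation}\label{eq:schur}
\det\begin{pmatrix}I_3&-V\\U_j&I_r\end{pmatrix}=\det M_j .
\end{equation}

Let $W_j(x,y,z)$ be the matrix obtained from this block matrix by moving its third row and its third column to the last place. This does not change the determinant. Put $n=r+2$. The rows of $W_j(x,y,z)$, numbered $0,\dots,n$, have the form
\[
X(x),\quad Y(y),\quad T_1^+,\ \dots,\ T_j^+,\quad T_{j+1}^-,\ \dots,\ T_r^-,\quad Z(z).
\]
Here $X,Y,Z$ are affine maps into $\Lambda=\Z^{n+1}$, and the $T_i^\pm$ are constant vectors. None of them depends on $j$. By Lemma~\ref{lem:tests}\ref{t:c}, $Z$ is injective.

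Let $A_X,A_Y,A_Z\subseteq\Lambda$ be the images of the linear parts of $X,Y,Z$. We define a ladder by the following table.
\[
\begin{array}{c|ccc}
i&A_i&P_i&Q_i\\\hline
1&A_X&X(\Z^m)&Y(0)+A_X\\
2&A_Y&Y(\Z^m)&T_1^-+A_Y\\
j+2\quad(1\le j\le r-1)&0&\{T_j^+\}&\{T_{j+1}^-\}\\
n&A_Z&T_r^++A_Z&Z(\Z^3)
\end{array}
\]
Since $M_0=I$, the pair
\[
\pi(z)=\bigl(W_0(0,0,z),\tfrac12\bigr)
\]
is a position for every $z\in\Z^3$. The table also shows that, for $1\le j\le r-1$,
\begin{equation}\label{eq:gate}
\text{every position with cursor }j+\tfrac32\text{ has a matrix of the form }W_j(x,y,z).
\end{equation}

\begin{proposition}\label{prop:ladder}
We have $\pi(z)\sim\pi(z')$ if and only if there is a finite sequence $z=z^{0},z^1,\dots,z^{t}=z'$, with $t\geq0$, in which any two consecutive terms lie in a common set $L(d_1,d_2)$ with $(d_1,d_2)\in D$.
\end{proposition}

\begin{proof}
Suppose that $z,z'\in L(d_1,d_2)$ with $(d_1,d_2)\in D$, and choose $x\in\Sigma$ with $(x_1,x_2)=(d_1,d_2)$. By \eqref{eq:schur} and Lemma~\ref{lem:tests},
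\[
\pi(z),\quad \bigl(W_0(x,0,z),\tfrac12\bigr),\quad \bigl(W_j(x,x,z),j+\tfrac32\bigr)\quad(j=0,1,\dots,r)
\]
is a sequence of positions. Consecutive terms are adjacent at $0,1,\dots,n-1$ in turn. The same is true with $z'$ in place of $z$. The final terms of the two sequences have cursor $n-\frac12$ and differ only in row $n$, so they are adjacent. Hence $\pi(z)\sim\pi(z')$. This proves sufficiency.

Conversely, take a sequence of adjacent positions from $\pi(z)$ to $\pi(z')$. Call a maximal run of consecutive terms with $\tau\ge2$ an \emph{excursion}. The sequence begins and ends outside all excursions. Outside the excursions, row $n$ lies in $Q_n=Z(\Z^3)$. It can change only in a step whose two cursors are at least $n-\frac12$, and hence only inside an excursion.

Consider an excursion during which row $n$ changes. Let this row be $Z(u)$ just before the excursion and $Z(u')$ just after it. Rows $0$ and $1$ are constant throughout the excursion, and lie in $P_1$ and $P_2$. Write them as $X(x)$ and $Y(y)$.

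Between the start of the excursion and the first change of row $n$, the cursor takes every value $j+\frac32$ with $1\le j\le r-1$. By \eqref{eq:gate}, the matrix at such a moment is $W_j(x,y,u)$. It has determinant one, so $\det M_j(x,y,u)=1$. Thus $(x,y,u)$ is a solution, by Lemma~\ref{lem:tests}.

Between the last change of row $n$ and the end of the excursion, the cursor takes all these values again. So $(x,y,u')$ is a solution too. Hence $u,u'\in L(x_1,x_2)$ and $(x_1,x_2)\in D$. Since $Z$ is injective, taking the excursions in order produces the required sequence from $z$ to $z'$.
\end{proof}

\subsection{A universality result}

\begin{theorem}\label{thm:main}
Let $\approx$ be a computably enumerable equivalence relation on $\N_0$. There are positive integers $d$ and $p_1,q_1,\dots,p_d,q_d$ such that the groups
\[
G_k=\Bigl\langle a,t_1,\dots,t_d\Bigm|
t_ia^{p_i}t_i^{-1}=a^{q_i}\ (i<d),\quad
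t_da^{p_d}t_d^{-1}=a^{2^k3^{k^2}5^{k^3}q_d}\Bigr\rangle
\]
satisfy $G_k\cong G_l$ if and only if $k\approx l$. When this holds, the corresponding roses are joined by slides.
\end{theorem}

\begin{proof}
Put $\nu(k)=(k,k^2,k^3)$ and $L_{k,l}=L(k+l,kl)$. For $k\ne l$, the set $L_{k,l}$ contains $\nu(k)$ and $\nu(l)$, so it consists of the integer points on the line through them. Any four distinct points $\nu(k)$ are affinely independent, by Vandermonde's determinant. This has two consequences for $k\ne l$ and $k'\ne l'$.
\begin{enumerate}[(a)]
\item If $\nu(j)\in L_{k,l}$, then $j\in\{k,l\}$.
\item If $L_{k,l}$ meets $L_{k',l'}$, then $\{k,l\}$ meets $\{k',l'\}$.
\end{enumerate}

We apply Proposition~\ref{prop:ladder} to the computably enumerable set
\[
D=\{(k+l,kl)\mid k\approx l,\ k\ne l\}.
\]
It shows at once that $k\approx l$ implies $\pi(\nu(k))\sim\pi(\nu(l))$. Conversely, suppose that $\pi(\nu(k))\sim\pi(\nu(l))$ with $k\neq l$. Then there are sets $L_{k_1,l_1},\dots,L_{k_t,l_t}$, with $k_i\approx l_i$ and $k_i\ne l_i$, such that the first contains $\nu(k)$, the last contains $\nu(l)$, and consecutive ones meet. By (a) and (b), the numbers $k$, $l$, $k_i$ and $l_i$ all lie in one class of $\approx$. Thus
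\begin{equation}\label{eq:ceer}
\pi(\nu(k))\sim\pi(\nu(l))\iff k\approx l .
\end{equation}

It remains to choose the roses. Write $Z(z)=Z(0)+z_1g_1+z_2g_2+z_3g_3$, where $g_1,g_2,g_3\in A_n\subseteq K_n$. In Section~\ref{sec:standard} we may arrange that $2,3,5\in\Pi$ and that $\theta(2),\theta(3),\theta(5)$ are the elements of $S_n$ over $g_1,g_2,g_3$. The tuple of $\pi(\nu(k))$ is then obtained from that of $\pi(0)$ by multiplying the last entry, which lies in $S_n$, by $\theta(2^k3^{k^2}5^{k^3})$.

Choose a rose in standard form for $\pi(0)$. List its loops as $(p_1,q_1),\dots,(p_d,q_d)$, ending with the $n$th row loop, oriented so that $\theta(p_d)=\sigma_n$. Then $G_k$ is the group of a rose in standard form for $\pi(\nu(k))$. The result follows from \eqref{eq:ceer} and Theorem~\ref{thm:dictionary}.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Decision problems}

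\begin{corollary}\label{cor:undecidable}
The isomorphism problem for generalized Baumslag--Solitar groups is undecidable. In fact, there are an integer $d$ and a GBS group $G$ such that no algorithm decides, given positive integers $p_1,q_1,\dots,p_d,q_d$, whether the group \eqref{eq:rose} is isomorphic to $G$.
\end{corollary}

\begin{proof}
Let $E\subseteq\N_0$ be computably enumerable and not computable, with $0\in E$. Put $k\approx l$ if $k=l$ or $k,l\in E$. The groups of Theorem~\ref{thm:main} satisfy $G_k\cong G_0$ if and only if $k\in E$.
\end{proof}

We have not tried to make $d$ small. By \cite{ACK3} it must be at least three, and our argument does not determine the least possible value.

\begin{corollary}
No computable function of two roses bounds the number of slides needed to join them whenever they are joined by slides.
\end{corollary}

\begin{proof}
A rose admits only finitely many slides. By the last sentence of Theorem~\ref{thm:main}, such a bound would decide whether $G_k\cong G_0$ by a finite search.
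\end{proof}

Miller \cite{Mil} showed that every computably enumerable equivalence relation reduces computably to isomorphism of finitely presented groups. Theorem~\ref{thm:main} says that GBS groups already suffice. In particular we have the following.

\begin{corollary}
There are an integer $d$ and an algorithm which assigns to every finite group presentation $\mathcal P$ a rose $R_{\mathcal P}$ with $d$ loops, such that $\mathcal P$ and $\mathcal Q$ present isomorphic groups if and only if $G(R_{\mathcal P})\cong G(R_{\mathcal Q})$.
\end{corollary}

\begin{proof}
Number the finite presentations effectively. By Tietze's theorem, isomorphism becomes a computably enumerable equivalence relation on $\N_0$. Apply Theorem~\ref{thm:main} to it.
\end{proof}

\subsection{Adding one loop}

The matrices of the positions $\pi(\nu(k))$ differ by row additions, so the groups $G_k$ are distinguished only by the question of whether these additions are legal. One more loop removes this obstruction.

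\begin{proposition}
For the groups constructed in Theorem~\ref{thm:main}, there are positive integers $p$ and $q$ such that the HNN extensions
\[
\langle G_k,t\mid ta^pt^{-1}=a^q\rangle,\qquad k\in\N_0,
\]
are all isomorphic.
\end{proposition}

\begin{proof}
Choose $p,q\in\ell\langle\Pi\rangle$ such that $\theta(p)\in S_n$ and $\theta(q)\in S_\infty$ both lie over $0$. By Lemma~\ref{lem:slides}, a loop labelled $(p,q)$ lets us move $\xi_n$ between $S_n$ and $S_\infty$ without changing $h(\xi_n)$, whenever $h(\xi_n)\in K_n$. While $\xi_n$ is in $S_\infty$, we can add any integer combination of the other rows to row $n$, as in the proof of Proposition~\ref{prop:realize}. The matrices $W_0(0,0,\nu(k))$ and $W_0(0,0,0)$ have determinant one and differ only in row $n$, so they are related in this way. Hence the enlarged roses are joined by slides.
\end{proof}

\end{document}
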